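\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
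\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\COR}{COR}
\DeclareMathOperator{\CUT}{CUT}
\DeclareMathOperator{\PSD}{PSD}

\title{Lower bounds for Brascamp-Lieb and moment polytope formulations,\\
via Krull-Schmidt decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brascamp-Lieb (BL) polytopes, and more generally the moment polytopes of reductive group actions, are specified by a small amount of linear algebra and yet may have exponentially many facets. Garg, Gurvits, Oliveira and Wigderson~\cite{GGOW} proposed them as a language for combinatorial optimization. We prove unconditional limits on what this language can express.

Consider any affine image of any affine section of a moment polytope of an $n$-dimensional representation. We show that:
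(1) if it is the cut or correlation polytope on $N$ points, then $n\ge 2^{N^{1/3-o(1)}}$;
(2) if it is the traveling salesman polytope on $N$ cities, then $n\ge 2^{N^{1/6-o(1)}}$;
(3) the first bound holds for every relaxation of the cut polytope that is contained in the Goemans-Williamson relaxation, so small moment polytopes cannot simulate semidefinite programs.
The same bounds hold for BL polytopes of arbitrary rank. We assume no symmetry and no bound on the numbers involved, and the group may be any connected reductive group.

The proof turns a formulation into identities between families of filtered vector spaces. We then follow the indecomposable summands of these families along a random chain of subspaces, halving their size at every step. The corresponding question for the perfect matching polytope remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

We begin with the polytopes in question and with the meaning of a formulation in terms of them. Next we review earlier work and state our lower bounds. We end the introduction with the idea of the proof in the Brascamp-Lieb case, where it needs no representation theory.

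\subsection{Moment polytope formulations: basic notions}

Let $\mathbf B=(B_1,\dots,B_r)$ be linear maps $B_j:\R^{n_0}\to\R^{n_j}$. By a theorem of Bennett, Carbery, Christ and Tao~\cite{BCCT}, the exponents $\mathbf p\ge 0$ for which the Brascamp-Lieb inequality holds with a finite constant are those with
\begin{equation}\label{eq:bl}
n_0=\sum_j p_jn_j,\qquad \dim U\le\sum_j p_j\dim(B_jU)\quad\text{for all subspaces }U\subseteq\R^{n_0}.
\end{equation}
They form the \emph{BL polytope} $P_{\mathbf B}$. Its \emph{rank} is $\max_{j\ge1}n_j$.

Now let a connected reductive group $G$ act rationally on a complex vector space $V$. Let $\cX\subseteq\mathbb P(V)$ be an irreducible $G$-stable closed subvariety, for example an orbit closure. The \emph{moment polytope} $\Delta(\cX)$ is the set of spectra of the moment map on $\cX$; we recall an algebraic description in Section~\ref{sec:reduction}. Examples are the Horn polytopes, which describe eigenvalues of sums of Hermitian matrices, and the polytopes of spectra of marginals of tensors. These polytopes are the subject of \emph{non-commutative optimization}~\cite{BFGOWW}, in which commutative groups correspond to linear programming.

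A \emph{BL formulation} or \emph{moment polytope formulation} of a convex set $P$ is an expression
\[
P=\pi(\Delta\cap\cA),
\]
where $\Delta$ is a BL polytope or a moment polytope, $\cA$ is an affine subspace and $\pi$ is an affine map. So auxiliary variables and linear equations come for free, as they do in extended formulations.

\paragraph{\textit{Size conventions}}
The \emph{size} of a BL formulation is the number $n_0\sum_{j\ge1}n_j$ of matrix entries. The size of a moment polytope formulation is $\dim V$. We do not charge for bit lengths or for the denominators of the exponents. Logarithms are to base $2$.

\subsection{Moment polytope formulations: known and new results}

\paragraph{\textit{What can be expressed}}
Garg, Gurvits, Oliveira and Wigderson~\cite{GGOW} gave membership and separation algorithms for BL polytopes, running in time polynomial in the bit length of the maps and in the common denominator of the exponents. They showed that linear matroid intersection polytopes are BL polytopes of rank $2$, and asked which other combinatorial problems can be encoded in this way. The rank-$2$ BL polytopes were later identified with fractional linear matroid matching polytopes, and have polynomial time algorithms~\cite{FSG,HIOS}. Much less is known in higher rank. The question of combinatorial applications was raised again for general moment polytopes in~\cite{BFGOWW}; see~\cite{DSW} for recent algorithms that optimize over them.

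\paragraph{\textit{What cannot be expressed}}
For linear programs the analogous question was posed by Yannakakis~\cite{Yan}. The central example is the correlation polytope
\[
\COR(N)=\conv\{zz^T: z\in\{0,1\}^N\}.
\]

\begin{theorem}[\cite{FMPTW}]\label{thm:lp}
Every linear extended formulation of $\COR(N)$ has $2^{\Omega(N)}$ inequalities.
\end{theorem}

Rothvoss~\cite{Rot} proved an exponential bound for the perfect matching polytope. Lower bounds for semidefinite programs are due to Lee, Raghavendra and Steurer~\cite{LRS}, with recent strengthenings and extensions in~\cite{KL,OAI}. These results do not cover our setting, since no general conversion of moment polytopes into small linear or semidefinite programs is known.

The known barriers for non-commutative optimization are of other kinds. Franks and Reichenbach~\cite{FR} exhibit obstacles for particular algorithms. Makam and Wigderson~\cite{MW} show that the variety of singular matrix tuples, in its given embedding, is not a null cone. We know of no earlier superpolynomial lower bound on the size of general formulations of an explicit polytope, even in the BL case. Our main result is such a bound. Write $\PSD(N)$ for the cone of real positive semidefinite $N\times N$ matrices.

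\begin{theorem}[Theorem~\ref{thm:main} rephrased]\label{thm:intro}
Let $\COR(N)\subseteq P\subseteq\PSD(N)$. Every BL formulation and every moment polytope formulation of $P$ has size
\[
2^{\Omega\left((N/\log N)^{1/3}\right)}.
\]
\end{theorem}

\begin{theorem}[Corollaries~\ref{cor:cut} and~\ref{cor:tsp} rephrased]\label{thm:intro2}
The bound of Theorem~\ref{thm:intro} holds for the cut polytope on $N$ vertices, and for every convex set between it and its Goemans-Williamson relaxation. For the traveling salesman polytope on $N$ cities, and for the stable set polytopes of some $N$-vertex graphs, the size is $2^{\Omega(N^{1/6}/\log^{1/3}N)}$.
\end{theorem}

The statement about relaxations is not a reflection of NP-hardness. One can optimize over the Goemans-Williamson relaxation~\cite{GW} to any precision in polynomial time, and still no small moment polytope gives a relaxation that is at least as tight.

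\subsection{The lower bound via halving}

Here is an informal account of the proof for BL polytopes. Integer vectors $x$, written in binary, give vertices of the correlation polytope. Real vectors $y$ give valid inequalities, with slack $(x\cdot y)^2$. A BL formulation assigns exponents $\mathbf p(x)$ to each $x$. Suppose for simplicity that it assigns a single subspace $U_y$ to each $y$, so that the inequality in~\eqref{eq:bl} is tight exactly when $x\cdot y=0$.

Let $M_0$ be the space $\R^{n_0}$ together with all the subspaces $U_y$, and let $M_j$ be $\R^{n_j}$ with the subspaces $B_jU_y$. Feasibility of a rational $\mathbf p(x)$ is certified by an invertible block matrix whose blocks are multiples of the $B_j$. If we keep only the subspaces with $y\perp x$, tightness makes this matrix an isomorphism of subspace configurations. Hence the formal combination
\[
\rho=\sum_jp_j(x)[M_j]-[M_0]
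\]
cancels once we restrict to $y\perp x$ and decompose into indecomposable summands.

Our goal is a subspace $W$ with $x\notin W$ such that $\rho$ also cancels after restricting to $y\perp W$. Then every $y\perp W$ is tight for $x$, which is absurd.

The difficulty is that a configuration can decompose in exponentially many ways as $x$ varies. But a configuration of dimension at most $2D$ has \emph{at most one} summand of dimension greater than $D$. The fate of these large summands is described by polynomially many events: one of them disappears, or two of them become isomorphic. By the rectangle bound behind Theorem~\ref{thm:lp}, we can find a low-dimensional subspace that avoids $x$ and whose vectors trigger every event that $x$ triggers. After restricting to its orthogonal complement, only summands of dimension at most $D$ remain in $\rho$. An additive construction keeps $x$ random enough to repeat this step, and after logarithmically many steps nothing remains.

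For a general group, the certificate of feasibility is no longer an isomorphism. We use the Casimir operator to rewrite it in terms of relations among triples of summands. A second halving argument removes these relations.

\paragraph{\textit{Dictionary}}
The following table matches the account above with the general proof.

\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{BL polytopes} & \textbf{Reductive group actions}\\ \hline
Linear maps $\mathbf B$ & Vector $v\in V$\\ \hline
Feasible exponents & Orbit cone of $v$\\ \hline
Subspaces $U$ and $B_jU$ & Filtration of $V$\\ \hline
Inverse of the block matrix & Logarithmic derivative of a semi-invariant\\ \hline
Configuration of subspaces & System of filtrations\\ \hline
\end{tabular}
\end{center}

\paragraph{\textit{Organization of the paper}}
Section~\ref{sec:cones} introduces orbit cones and extracts a factorization from a formulation. Section~\ref{sec:reduction} reduces both kinds of polytopes to orbit cones. Section~\ref{sec:systems} turns a factorization into relations among indecomposable summands, and Section~\ref{sec:chain} constructs the chain of subspaces. We prove Theorem~\ref{thm:intro} in Section~\ref{sec:main} and Theorem~\ref{thm:intro2} in Section~\ref{sec:special}. Open questions are collected in Section~\ref{sec:open}.

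\section{Orbit cones}\label{sec:cones}

In this section we fix the model in which the lower bound is proved. Throughout, $G$ is a connected complex reductive group with Lie algebra $\g$, and $V$ is a finite-dimensional rational representation. We write the character group $X(G)$ additively. A polynomial $F$ on $V$ is a \emph{semi-invariant of weight} $\chi\in X(G)$ if $F(gu)=\chi(g)F(u)$ for all $g$ and $u$. For a one-parameter subgroup $\lambda$, the integer $\ang{\chi,\lambda}$ is defined by $\chi(\lambda(t))=t^{\ang{\chi,\lambda}}$.

\begin{definition}[\textbf{Orbit cones and lifts}]
The \emph{orbit cone} $C(v)\subseteq X(G)\otimes\R$ of $v\in V$ is the convex cone generated by the weights of the semi-invariants that do not vanish at $v$. A \emph{lift} of a set $P$ is an expression $P=\pi(C(v)\cap\cA)$, with $\cA$ an affine subspace and $\pi$ an affine map. Its size is $\dim V$.
\end{definition}

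The name ``orbit cone'' is used in~\cite{BH} for tori, and lifts over general cones are studied in~\cite{GPT}. If $P$ has a lift of size $n$, then so do its affine images and its affine sections. For the diagonal torus acting on $\C^n$, the orbit cone of $(1,\dots,1)$ is the nonnegative orthant. So lifts include linear programs in standard form.

Let $\Lambda(v)$ be the set of one-parameter subgroups $\lambda$ for which $\lim_{t\to0}\lambda(t)v$ exists. We use King's form of the Hilbert-Mumford criterion.\footnote{King also requires $\chi$ to be trivial on the kernel of the representation. The inequalities imply this for a multiple of $\chi$.}

\begin{theorem}[{\cite[Proposition 2.5]{King}}]\label{thm:king}
Let $\chi\in X(G)$. Some positive multiple of $\chi$ is the weight of a semi-invariant not vanishing at $v$ if and only if $\ang{\chi,\lambda}\ge0$ for all $\lambda\in\Lambda(v)$.
\end{theorem}

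\begin{corollary}\label{cor:ineq}
$C(v)=\{\sigma:\ang{\sigma,\lambda}\ge0\text{ for all }\lambda\in\Lambda(v)\}$, and finitely many of these inequalities suffice.
\end{corollary}

\begin{proof}
Every $\lambda$ has the form $g\mu g^{-1}$ with $\mu$ in a fixed maximal torus, and $\ang{\sigma,\lambda}=\ang{\sigma,\mu}$. We have $\lambda\in\Lambda(v)$ if and only if $\mu$ is nonnegative on the weights in the support of $g^{-1}v$. There are finitely many possible supports, and each confines $\mu$ to a finitely generated rational cone. So finitely many inequalities suffice, and they define a rational polyhedral cone. This cone is generated by its integer points, so it equals $C(v)$ by Theorem~\ref{thm:king}.
\end{proof}

Next comes the analogue of Yannakakis' factorization of a slack matrix~\cite{Yan}. Given a diagonalizable operator $\xi_y$ on $V$ with real eigenvalues, write $V_y^{\ge t}$ for the sum of its eigenspaces with eigenvalue at least $t$. Define $V_y^{>t}$ similarly.

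\begin{definition}[\textbf{Factorization}]\label{def:fact}
Let $X\subseteq\R^k$. A \emph{factorization for $X$} consists of a connected reductive group $G\subseteq\GL(V)$, a vector $v\in V$, elements $\xi_y\in\g$ for $y\in\R^k$, and functionals $w_x\in V^*$ for $x\in X$, such that:
\begin{enumerate}
\item[(F1)] $\xi_y$ is diagonalizable with real eigenvalues, and $v\in V_y^{\ge0}$.
\item[(F2)] The functional $\eta\mapsto w_x(\eta v)$ vanishes on $[\g,\g]$.
\item[(F3)] If $x\cdot y=0$, then $w_x$ vanishes on $V_y^{>0}$.
\item[(F4)] If $x\cdot y\ne0$, then $w_x(\xi_yv)\ne0$.
\end{enumerate}
Its size is $\dim V$.
\end{definition}

\begin{lemma}\label{lem:fact}
Let $\COR(N)\subseteq P\subseteq\PSD(N)$ and $kb\le N$. If $P$ has a lift of size $n$, then $X=\{0,\dots,2^b-1\}^k$ has a factorization of size $n^2$.
\end{lemma}

\begin{proof}
Let $P=\pi(C(v)\cap\cA)$. Weights of semi-invariants are characters of the image of $G$ in $\GL(V)$, so we may replace $G$ by this image. Then $X(G)$ has rank at most $n$.

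Binary expansion gives a linear map $J:\R^N\to\R^k$ with $J(\{0,1\}^N)=X$. For each $x\in X$ choose $\sigma_x\in C(v)\cap\cA$ with $J\pi(\sigma_x)J^T=xx^T$. For $y\in\R^k$, the affine function $\sigma\mapsto y^TJ\pi(\sigma)J^Ty$ is nonnegative on $C(v)\cap\cA$. By Corollary~\ref{cor:ineq}, Farkas' lemma and Carath\'eodory's theorem, it agrees on $\cA$ with
\[
c_y+\sum_{i=1}^n c_{y,i}\ang{\sigma,\lambda_{y,i}}
\]
for some $c_y,c_{y,i}\ge0$ and $\lambda_{y,i}\in\Lambda(v)$. Evaluating at $\sigma_0$ gives $c_y=0$. Therefore
\begin{equation}\label{eq:slack}
(x\cdot y)^2=\sum_{i=1}^n c_{y,i}\ang{\sigma_x,\lambda_{y,i}},
\end{equation}
and all terms on the right are nonnegative.

Write $\sigma_x=\sum_j\alpha_j\chi_j$, where $\alpha_j>0$ and $\chi_j$ is the weight of a semi-invariant $F_j$ with $F_j(v)\ne0$. Put
\[
w_x=\sum_j\alpha_j\,\frac{d_vF_j}{F_j(v)}\in V^*.
\]
Differentiating $F_j(gv)=\chi_j(g)F_j(v)$ gives $w_x(\eta v)=\sum_j\alpha_j\,d\chi_j(\eta)$ for $\eta\in\g$. This functional vanishes on $[\g,\g]$. On the infinitesimal generator $\dot\lambda\in\g$ of a one-parameter subgroup $\lambda$, it takes the value $\ang{\sigma_x,\lambda}$.

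Suppose that $\lambda\in\Lambda(v)$ and $\ang{\sigma_x,\lambda}=0$. Each $\ang{\chi_j,\lambda}$ is nonnegative, hence zero, so each $F_j$ is $\lambda$-invariant. If $u$ lies in the sum of the positive eigenspaces of $\dot\lambda$, then $\lambda(t)u\to0$, and so
\[
F_j(v+u)=\lim_{t\to0}F_j(\lambda(t)(v+u))=\lim_{t\to0}F_j(\lambda(t)v)=F_j(v).
\]
Thus $w_x$ vanishes on these eigenspaces.

Now let $G^n$ act on $V^{\oplus n}$. Take the vector $(v,\dots,v)$, the functionals $(w_x,\dots,w_x)$ and the operators $\xi_y=(c_{y,i}\dot\lambda_{y,i})_{i\le n}$. Properties (F1) and (F2) hold by construction. Properties (F3) and (F4) follow from~\eqref{eq:slack} and the last two paragraphs.
\end{proof}

\section{Reduction from BL and moment polytopes to orbit cones}\label{sec:reduction}

We now show that a lower bound for lifts applies to both kinds of formulation. The first reduction is the quiver interpretation of BL data~\cite{King,GGOW}. The second is a version of the shifting trick~\cite{Ness,Brion}, in which a flag is encoded by linear maps, as in the flag quivers of~\cite{DW}. We give the proofs in order to keep track of dimensions.

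\begin{proposition}\label{prop:bl}
A BL polytope of size $n$ has a lift of size $n$.
\end{proposition}

\begin{proof}
Let $\prod_{j=0}^r\GL_{n_j}(\C)$ act on tuples of complex matrices by $B_j\mapsto g_jB_jg_0^{-1}$. We claim that $\mathbf p\in P_{\mathbf B}$ if and only if $\sigma=\sum_{j\ge1}p_j\det_j-\det_0$ lies in $C(\mathbf B)$.

A one-parameter subgroup $\lambda$ grades each $\C^{n_j}$ by integers. Let $U_j^t$ be the part of degree at least $t$. Then $\lambda\in\Lambda(\mathbf B)$ if and only if $B_jU_0^t\subseteq U_j^t$ for all $j$ and $t$. The gradings that put all spaces in one common degree give the condition $n_0=\sum_jp_jn_j$. Under this condition we may shift all degrees to be nonnegative, and then
\[
\ang{\sigma,\lambda}=\sum_{t\ge1}\Big(\sum_{j\ge1}p_j\dim U_j^t-\dim U_0^t\Big).
\]
So the remaining conditions in Corollary~\ref{cor:ineq} say that $\dim U_0\le\sum_jp_j\dim U_j$ whenever $B_jU_0\subseteq U_j$ for all $j$. Equivalently, $\mathbf p\ge0$ and the inequalities~\eqref{eq:bl} hold for all complex subspaces.

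Finally, the function $U\mapsto\dim U-\sum_jp_j\dim(B_jU)$ is supermodular. If $U$ maximizes it, then so do $\overline U$ and $U+\overline U$. Hence real subspaces suffice.
\end{proof}

Let $B\subseteq G$ be a Borel subgroup. Define $C_B(v)\subseteq X(B)\otimes\R$ in the same way as $C(v)$, but using semi-invariants of $B$.

\begin{construction}\label{con:flags}
For each simple root $\alpha_i$, let $\nil_i\subseteq\g$ be the nilradical of the corresponding maximal parabolic subalgebra, with inclusion map $\iota_i$. Put
\[
\wt G=G\times\prod_i\GL(\nil_i),\qquad \wt V=V\oplus\bigoplus_i\Hom(\nil_i,\g),\qquad \wt v=(v,\iota).
\]
The action is $(g,h)(u,\phi)=(gu,(\Ad(g)\phi_ih_i^{-1})_i)$. Embed $B$ in $\wt G$ by $g\mapsto(g,(\Ad(g)|_{\nil_i})_i)$. This copy of $B$ fixes $\iota$.
\end{construction}

\begin{lemma}\label{lem:flags}
Restriction of characters from $\wt G$ to $B$ maps $C(\wt v)$ onto $C_B(v)$.
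\end{lemma}

\begin{proof}
If $\wt F$ is a $\wt G$-semi-invariant, then $\wt F(\cdot,\iota)$ is a $B$-semi-invariant with the restricted weight. So it suffices to show that every nonzero $B$-semi-invariant $F$ has a power of this form.

Let $F$ have weight $\psi$. For the action $(gF)(u)=F(g^{-1}u)$, it is a highest weight vector of weight $-\psi$, so $-\psi$ is dominant. Let $\gamma_i$ be the sum of the roots in $\nil_i$. It is positive on the $i$-th simple coroot and zero on the others. Hence there are integers $a>0$ and $k_i\ge0$, and a character $\chi\in X(G)$, with $-a\psi=\chi+\sum_ik_i\gamma_i$. Fix a generator of the top exterior power of each $\nil_i$, and put
\[
\omega(\phi)=1\otimes\bigotimes_i(\wedge^{\dim\nil_i}\phi_i)^{\otimes k_i}\ \in\ E:=\C_\chi\otimes\bigotimes_i(\wedge^{\dim\nil_i}\g)^{\otimes k_i}.
\]
The vector $\omega(\iota)$ is a highest weight vector of weight $-a\psi$. By complete reducibility, there is a $G$-equivariant linear map $\Phi:E\to\C[V]$ with $\Phi(\omega(\iota))=F^a$. The polynomial $\wt F(u,\phi)=\Phi(\omega(\phi))(u)$ satisfies
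\[
\wt F((g,h)(u,\phi))=\chi(g)^{-1}\prod_i\det(h_i)^{-k_i}\,\wt F(u,\phi),
\]
and $\wt F(\cdot,\iota)=F^a$.
\end{proof}

We use two standard facts. The first is the description of moment polytopes due to Mumford~\cite[Appendix]{Ness} and Brion~\cite{Brion}. Up to a linear change of coordinates that depends on conventions, $\Delta(\cX)$ is the convex hull of the points $\psi/d$, where $\psi$ is the weight of a homogeneous $B$-semi-invariant of degree $d\ge1$ that is not identically zero on $\cX$. The second is that the algebra spanned by the $B$-semi-invariants in $\C[V]$ is finitely generated~\cite[Theorem 9.4]{Gro}.

\begin{proposition}\label{prop:moment}
A moment polytope of size $n$ has a lift of size at most $n+n^5$.
\end{proposition}

\begin{proof}
Choose finitely many homogeneous $B$-semi-invariants that generate the algebra above. Since $\cX$ is irreducible, its affine cone contains a point $v$ at which every generator that is not identically zero on $\cX$ is nonzero. A homogeneous semi-invariant is a linear combination of monomials in the generators, all with its weight and degree. If it is nonzero on $\cX$, then one of these monomials is nonzero at $v$.

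Let $\C^*$ act on $V$ by scalars, so that its weights record the degree. We conclude that $C_{B\times\C^*}(v)$ is the cone over $\Delta(\cX)\times\{1\}$. Now apply Lemma~\ref{lem:flags} to the image of $G\times\C^*$ in $\GL(V)$. This group has at most $n$ simple roots and dimension at most $n^2$, so $\dim\wt V\le n+n^5$.
\end{proof}

\section{Systems of filtrations}\label{sec:systems}

In this section we fix a factorization for a set $X\subseteq\R^k$ and restate it in terms of indecomposable objects. Vector spaces with several filtrations are a familiar tool in invariant theory; see for example~\cite{Tot}.

\subsection{Atoms and classes}

By a \emph{filtration} of a finite-dimensional complex vector space $A$ we mean the family $(A^{\ge t})_{t\in\R}$ defined, as before, by some diagonalizable operator $\xi$ with real eigenvalues. We say that $\xi$ \emph{splits} the filtration. The operator is not part of the data, but its trace is determined by the filtration and is called the \emph{degree}.

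\begin{definition}[\textbf{Systems}]
Let $W\subseteq\R^k$ be a linear subspace. A \emph{$W$-system} is a vector space $A$ with one filtration $(A_y^{\ge t})_t$ for each $y\in W^\perp$. A \emph{morphism} $A\to A'$ is a linear map that sends each $A_y^{\ge t}$ into $(A')_y^{\ge t}$. For $W\subseteq W'$, the \emph{restriction} $A|_{W'}$ keeps only the filtrations with $y\perp W'$.
\end{definition}

Direct sums, tensor products and duals are defined by the operators $\xi\oplus\xi'$, $\xi\otimes1+1\otimes\xi'$ and $-\xi^T$. The resulting filtrations do not depend on the splittings. The unit system $\one$ is $\C$ with $\xi=0$. Morphisms $A\to A'$ are the elements of $A'\otimes A^*$ that lie in the nonnegative part of every filtration. Tensor products and transposes of morphisms are morphisms, and so are contractions and permutations of tensor factors.

An idempotent endomorphism splits a system into its image and its kernel. In particular, the generalized eigenspaces of any endomorphism are direct summands. So every endomorphism of an indecomposable system is a scalar plus a nilpotent, and the Krull-Schmidt theorem applies (see~\cite{Kra}). It says that a system is a direct sum of indecomposables, uniquely up to isomorphism and order. Moreover, if the distinct indecomposables $a$ occur with multiplicities $m_a$, then the endomorphism algebra modulo its radical is $\prod_a\mathrm{Mat}_{m_a}(\C)$.

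The operators $\xi_y$ make $V$, $V^*$ and $\g$ into $0$-systems, where $0$ is the zero subspace. All $G$-equivariant maps between their tensor products are morphisms. We put
\[
M=V\oplus V^*\oplus\g\oplus\one,\qquad m=(\dim V+1)^2\ge\dim M.
\]

\begin{definition}[\textbf{Atoms and classes}]
A \emph{$W$-atom} is an isomorphism class of indecomposable summands of $M|_W$. Let $\cK(W)$ be the complex vector space with the $W$-atoms as a basis, and let $\cK_D(W)$ be the span of the atoms of dimension at most $D$. A summand $A$ of $M|_W$ has a class $[A]\in\cK(W)$, the sum of its atoms counted with multiplicity. An endomorphism $e$ of $A$, with generalized eigenspaces $A_\theta$, has the class
\[
[e]=\sum_{\theta\in\C}\theta\,[A_\theta].
\]
\end{definition}

There are at most $m$ atoms for each $W$. For $W\subseteq W'$, restriction induces a linear map $\cK(W)\to\cK(W')$. It sends $\cK_D(W)$ into $\cK_D(W')$, and it sends the class of $e$ over $W$ to the class of $e$ over $W'$. For $y\perp W$, the degree of the $y$-th filtration defines a linear functional $\deg_y$ on $\cK(W)$. It commutes with restriction to $W'$ when $y\perp W'$.

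The class of an endomorphism is a form of the Hattori-Stallings trace. We need two of its properties.

\begin{lemma}\label{lem:trace}
Let $e$ be an endomorphism of a summand $A$ of $M|_W$.
\begin{enumerate}
\item If $A=\bigoplus_ia_i$ is a decomposition into indecomposables, with projections $\varepsilon_i$, then
\[
[e]=\sum_i\frac{\tr(e\varepsilon_i)}{\dim a_i}\,[a_i].
\]
In particular, $[e]$ is linear in $e$.
\item If $\xi$ splits the $y$-th filtration of $A$, then $\deg_y[e]=\tr(e\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\tr(e\varepsilon_i)/\dim a_i$ is the scalar part of the endomorphism $\varepsilon_ie\varepsilon_i$ of $a_i$. So the right side in item 1 is $\sum_a\tr(\bar e_a)[a]$, where $(\bar e_a)_a$ is the image of $e$ in $\prod_a\mathrm{Mat}_{m_a}(\C)$. This expression is linear, invariant under conjugation, and zero on nilpotents. By Krull-Schmidt, an idempotent is conjugate to a sum of some of the $\varepsilon_i$, so the expression sends it to the class of its image. Item 1 follows, because $e$ is a nilpotent endomorphism plus $\sum_\theta\theta\,\varepsilon_\theta$, where $\varepsilon_\theta$ is the projection onto $A_\theta$.

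For item 2, $\tr(e\xi)=\sum_tt\cdot\tr(e\mid A_y^{\ge t}/A_y^{>t})$. The summand $A_\theta$ contributes $\theta\deg_y[A_\theta]$ to this sum.
\end{proof}

\subsection{Relations}

\begin{definition}[\textbf{Linked triples}]
A triple $\tau=(a_1,a_2,a_3)$ of $W$-atoms is \emph{linked} if there are morphisms $\one\to a_1\otimes a_2\otimes a_3\to\one$ with nonzero composition. Its \emph{size} is $\dim a_1\cdot\dim a_2\cdot\dim a_3$, and its \emph{relation} is
\[
r(\tau)=\frac{[a_1]}{\dim a_1}+\frac{[a_2]}{\dim a_2}+\frac{[a_3]}{\dim a_3}.
\]
Let $\cR(W)\subseteq\cK(W)$ be the span of all these relations. Let $\cR_D(W)$ be the span of the relations of the linked triples of size at most $D$.
\end{definition}

Let $A_1,A_2,A_3$ be summands of $M|_W$, and let $T:\one\to A_1\otimes A_2\otimes A_3$ and $T^*:A_1\otimes A_2\otimes A_3\to\one$ be any two morphisms. Their first \emph{marginal} is the operator $e_1$ on $A_1$ defined by
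\[
\tr(e_1\eta)=T^*\big((\eta\otimes1\otimes1)T\big)\qquad\text{for all linear maps }\eta:A_1\to A_1.
\]
It is an endomorphism of the system $A_1$, since it is obtained by tensoring with $T$, exchanging the two copies of $A_1$, and applying $T^*$. The marginals $e_2$ and $e_3$ are defined in the same way.

\begin{lemma}\label{lem:rel}
The following statements hold.
\begin{enumerate}
\item The marginals of $T$ and $T^*$ satisfy $[e_1]+[e_2]+[e_3]\in\cR(W)$.
\item If $\tau$ is linked and $W\subseteq W'$, then $r(\tau)|_{W'}$ is a linear combination of relations of linked triples of $W'$-atoms whose sizes add up to at most the size of $\tau$. In particular, $\cR(W)|_{W'}\subseteq\cR(W')$.
\item If $y\perp W$, then $\deg_y$ vanishes on $\cR(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $A_1,A_2,A_3$ into indecomposables $a_i,a'_j,a''_l$, with projections $\varepsilon_i,\varepsilon'_j,\varepsilon''_l$. By Lemma~\ref{lem:trace},
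\begin{equation}\label{eq:expand}
[e_1]+[e_2]+[e_3]=\sum_{i,j,l}T^*\big((\varepsilon_i\otimes\varepsilon'_j\otimes\varepsilon''_l)T\big)
\left(\frac{[a_i]}{\dim a_i}+\frac{[a'_j]}{\dim a'_j}+\frac{[a''_l]}{\dim a''_l}\right).
\end{equation}
A triple with a nonzero coefficient is linked. This proves item 1.

Now let $\tau=(A_1,A_2,A_3)$ be a linked triple of atoms, and choose morphisms with $T^*T=1$. Each marginal has trace $1$, so $r(\tau)=[e_1]+[e_2]+[e_3]$. Item 2 follows by applying~\eqref{eq:expand} over $W'$, because the products $\dim a_i\cdot\dim a'_j\cdot\dim a''_l$ add up to the size of $\tau$.

For item 3, split the $y$-th filtrations of the three atoms, and let $\xi$ be the induced operator on their tensor product. By Lemma~\ref{lem:trace}, $\deg_yr(\tau)=T^*(\xi T)$. The vector $T$ lies in the nonnegative part of the filtration, so $\xi T$ lies in the positive part. The morphism $T^*$ vanishes there.
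\end{proof}

The next proposition is the only place in the rest of the proof where the group is used. We write $\ang x$ for the span of $x$.

\begin{proposition}\label{prop:casimir}
For every $x\in X$ there is a class $\rho\in\cK(0)$ such that
\[
\rho|_{\ang x}\in\cR(\ang x)\qquad\text{and}\qquad\deg_y\rho\ne0\ \text{ whenever }x\cdot y\ne0.
\]
\end{proposition}

\begin{proof}
We work with $\ang x$-systems and abbreviate $\cR=\cR(\ang x)$. Note that $[\one]=\frac13r(\one,\one,\one)\in\cR$. By (F1) and (F3), $v:\one\to V$ and $w_x:V\to\one$ are morphisms. Let $e=v\circ w_x$, so that $\tr(e\eta)=w_x(\eta v)$. Either $e$ is nilpotent, or it has one nonzero eigenvalue, whose generalized eigenspace is isomorphic to $\one$. In both cases $[e]\in\cR$.

Here $\End(V)=V\otimes V^*$ denotes the space of all linear operators. Give $V$ a Hermitian inner product that is invariant under a maximal compact subgroup of $G$. Then $\g$ has a basis of Hermitian operators $H_i$ with $\tr(H_iH_j)=\delta_{ij}$. The tensor $\sum_iH_i\otimes H_i$ is $G$-invariant, so the Casimir operator
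\[
\Omega=\sum_i(\ad H_i)^2
\]
on $\End(V)$ is $G$-equivariant. It is positive semidefinite, and its kernel consists of the operators that commute with $\g$.

The projection onto this kernel is $p(\Omega)$, for a polynomial $p$ with $p(0)=1$. The pseudo-inverse of $\Omega$ is $q(\Omega)$, for a polynomial $q$ with $q(0)=0$. Put
\[
e_0=p(\Omega)e,\qquad f=q(\Omega)e,\qquad\text{so that}\quad e=e_0+\Omega f.
\]
By equivariance, $f$ is an endomorphism of $V|_{\ang x}$. The operator $\Omega$ is symmetric for the trace form and maps $\g$ into $[\g,\g]$. So (F2) gives $\tr((\Omega^je)\eta)=0$ for all $j\ge1$ and $\eta\in\g$. Hence
\begin{equation}\label{eq:orth}
\tr(e_0\eta)=w_x(\eta v)\quad\text{and}\quad\tr(f\eta)=0\qquad\text{for all }\eta\in\g.
\end{equation}

The operator $e_0$ commutes with every $\xi_y$, so it is an endomorphism of the $0$-system $V$. Let $\rho=[e_0]\in\cK(0)$. By Lemma~\ref{lem:trace} and~\eqref{eq:orth}, $\deg_y\rho=w_x(\xi_yv)$. By (F4), this is nonzero when $x\cdot y\ne0$. Since $\rho|_{\ang x}=[e]-[\Omega f]$, it remains to prove that $[\Omega f]\in\cR$.

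On $\g\otimes V\otimes V^*=\g\otimes\End(V)$, consider the morphisms
\[
T=\sum_iH_i\otimes H_i,\qquad T^*(H\otimes S)=\tr([H,f]S).
\]
Their marginal on $\g$ is zero, because $\tr([H,f]H')=\tr(f[H',H])=0$ for $H,H'\in\g$, by~\eqref{eq:orth}. An operator $\eta$ on $V$ acts on $\End(V)$ by $S\mapsto\eta S$, and the operator $\eta^T$ on $V^*$ acts by $S\mapsto S\eta$. So the marginals on $V$ and $V^*$ are $h_1$ and $h_2^T$, where
\[
h_1=\sum_iH_i[H_i,f],\qquad h_2=\sum_i[H_i,f]H_i.
\]
Lemma~\ref{lem:rel} gives $[h_1]+[h_2^T]\in\cR$.

Next, on $\one\otimes V\otimes V^*$, take $T=\mathrm{id}_V$ and $T^*(S)=\tr(h_2S)$. The marginals are $\tr h_2$, $h_2$ and $h_2^T$. Since $[\one]\in\cR$, we get $[h_2]+[h_2^T]\in\cR$. Subtracting, $[\Omega f]=[h_1]-[h_2]\in\cR$.
\end{proof}

\section{Chains of subspaces}\label{sec:chain}

This section is combinatorial and does not depend on the previous ones. Its input is the rectangle bound for unique disjointness. The bound goes back to Razborov~\cite{Raz}, and we use the form proved by Kaibel and Weltge.

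\begin{theorem}[{\cite[proof of Theorem 1]{KW}}]\label{thm:kw}
Let $\mathcal F$ be a set of pairs $(S,T)$ of disjoint subsets of $[s]$. If $|S\cap T'|\ne1$ for all $(S,T),(S',T')\in\mathcal F$, then $|\mathcal F|\le2^s$.
\end{theorem}

\begin{definition}[\textbf{Imitation}]
Let $\cE$ be a family of subsets of $\R^k$. A subspace $W'$ \emph{imitates} a vector $x$ on $\cE$ if every member of $\cE$ that contains $x$ also meets $W'$.
\end{definition}

Given positive integers $L$ and $q$, we set
\begin{equation}\label{eq:param}
s=\lceil\log_{3/2}(4qL)\rceil,\qquad k=L(s+1),\qquad \beta=2^{\lceil\log(8k^3)\rceil},\qquad b=L\log\beta.
\end{equation}

\begin{theorem}[\textbf{Chains of imitating subspaces}]\label{thm:chain}
Suppose that for each $i\in[L]$ and each pair of subspaces $W\subseteq Z\subseteq\R^k$ we are given a family $\cE_i(W,Z)$ of at most $q$ subsets of $Z$. Then there are a vector $x\in\{0,\dots,2^b-1\}^k$ and subspaces $0=W_0\subseteq W_1\subseteq\dots\subseteq W_L$ such that:
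\begin{enumerate}
\item $x\notin W_L$.
\item For every $i\in[L]$, the subspace $W_i$ imitates $x$ on $\cE_i(W_{i-1},W_i+\ang x)$.
\end{enumerate}
\end{theorem}

We choose $x$ and the chain at random. At each level, $x$ will look like a random vertex of a cube, and $W_i$ will contain a random slice of that cube.

\begin{construction}\label{con:chain}
Index the coordinates of $\R^k$ by pairs $(i,j)$ with $i\in[L]$ and $0\le j\le s$. Let $Q_i=\beta^{L-i}$. At each level $i$, make the following choices, all independently.
\begin{itemize}
\item For each $j$, choose a vector $d_{i,j}$. Its coordinate $(i,j)$ is $1$, its coordinates $(i',j')$ with $i'>i$ are uniform in $\{0,\dots,Q_i-1\}$, and its other coordinates are $0$.
\item Choose $(S_i,T_i)$ uniformly from the $3^s$ pairs of disjoint subsets of $[s]$.
\end{itemize}
Put $z_i=d_{i,0}+\sum_{j\in S_i}d_{i,j}$ and $x=\sum_iz_i$. Write $x_{<i}$ and $x_{>i}$ for the sums of the $z_{i'}$ over $i'<i$ and over $i'>i$. For $t=(t_0,\dots,t_s)\in\R^{s+1}$, define the linear maps
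\[
u_i(t)=t_0-\sum_{j\in T_i}t_j,\qquad
g_i^0(t)=t_0\,x_{<i}+\sum_{j=0}^st_jd_{i,j},\qquad
g_i(t)=g_i^0(t)+u_i(t)\,x_{>i}.
\]
Finally, let $W_i=W_{i-1}+g_i(\ker u_i)$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
The entries of $z_i$ are integers between $0$ and $(s+1)Q_i$. So the entries of $x$ are nonnegative integers, of size at most $2(s+1)\beta^{L-1}<2^b$.

The vectors $d_{i,j}$ form a unitriangular basis of $\R^k$. Define a functional $y$ by
\[
y(d_{1,0})=1,\qquad y(d_{i,j})=-1\ \text{ for }j\in T_i,
\]
and by $y=0$ on the other basis vectors. Since $S_i\cap T_i=\emptyset$, we have $y(z_1)=1$ and $y(z_i)=0$ for $i>1$. It follows that $y(x)=1$, and that $y\circ g_i=u_i$ for every $i$. So $y$ vanishes on $W_L$, and item 1 holds for all outcomes.

It now suffices to show that item 2 fails at a given level $i$ with probability at most $1/(2L)$. For $S\subseteq[s]$ let $t^S=(1,1_S)$, so that $u_i(t^S)=1-|S\cap T_i|$. Then
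\begin{equation}\label{eq:cube}
g_i(t^{S_i})=x,\qquad g_i(t^S)\in W_i\ \text{ if }|S\cap T_i|=1,\qquad W_i+\ang x=W_{i-1}+\im g_i.
\end{equation}
The last identity holds because $t^{S_i}$ and $\ker u_i$ span $\R^{s+1}$.

Condition on the choices at all levels other than $i$. This fixes $x_{<i}$ and $x_{>i}$. It also fixes $W_{i-1}$, because $g_{i'}$ agrees with $g^0_{i'}$ on $\ker u_{i'}$, and $g^0_{i'}$ involves only levels up to $i'$.

Let $g:\R^{s+1}\to\R^k$ be linear and let $S,T\subseteq[s]$ be disjoint. Call $(g,S,T)$ \emph{bad} if there is a set $E\in\cE_i(W_{i-1},W_{i-1}+\im g)$ with
\[
g(t^S)\in E,\qquad g(t^{S'})\notin E\ \text{ for all $S'$ with }|S'\cap T|=1.
\]
By~\eqref{eq:cube}, if item 2 fails at level $i$ then $(g_i,S_i,T_i)$ is bad. For fixed $g$ and $E$, the pairs $(S,T)$ with the displayed property satisfy the hypothesis of Theorem~\ref{thm:kw}. The map $g_i^0$ is independent of $(S_i,T_i)$, so
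\[
\Pr[(g_i^0,S_i,T_i)\text{ is bad}]\le q\,(2/3)^s\le\frac1{4L}.
\]

It remains to compare $g_i$ with $g_i^0$. They are equal if $i=L$, so let $i<L$, and fix $(S_i,T_i)$. The map $g_i$ is obtained from $g_i^0$ by adding $0$ or $\pm x_{>i}$ to each of the $s+1$ vectors $d_{i,j}$. The integer vector $x_{>i}$ is supported on the coordinates in which the $d_{i,j}$ are uniformly random, and its entries are at most $2(s+1)Q_{i+1}$. Shifting a uniform element of $\{0,\dots,Q_i-1\}$ by an integer $c$ changes its distribution by at most $|c|/Q_i$ in total variation. So the total variation distance between $(g_i,S_i,T_i)$ and $(g_i^0,S_i,T_i)$ is at most
\[
(s+1)\cdot k\cdot\frac{2(s+1)}{\beta}\le\frac{(s+1)^2}{4k^2}\le\frac1{4L}.
\]
Thus level $i$ fails with probability at most $1/(2L)$. With probability at least $1/2$, no level fails.
\end{proof}

\section{Lower bound on the size of lifts}\label{sec:main}

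We return to the notation of Section~\ref{sec:systems}. The two lemmas below supply the families to which we apply Theorem~\ref{thm:chain}. In both, it is essential that the family depends neither on $x$ nor on $W'$.

\begin{lemma}[\textbf{Halving relations}]\label{lem:halfrel}
For all subspaces $W\subseteq Z$ and all $D>0$ there is a family $\cE$ of at most $m^3$ subsets of $Z$ with the following property. If $x\in Z$, $W\subseteq W'\subseteq Z$, and $W'$ imitates $x$ on $\cE$, then
\[
\cR_{2D}(W+\ang x)|_Z\ \subseteq\ \cR(W')|_Z+\cR_D(Z).
\]
\end{lemma}

\begin{proof}
For each linked triple $\tau$ of $Z$-atoms, put into $\cE$ the set
\[
E_\tau=\big\{x'\in Z:\ r(\tau)\in\cR(W+\ang{x'})|_Z+\cR_D(Z)\big\}.
\]
Let $\tau_0$ be a linked triple of $(W+\ang x)$-atoms of size at most $2D$. By Lemma~\ref{lem:rel}, $r(\tau_0)|_Z$ is a combination of relations of triples whose sizes add up to at most $2D$. At most one of these triples has size greater than $D$. So either $r(\tau_0)|_Z\in\cR_D(Z)$, and we are done, or
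\[
r(\tau_0)|_Z\in c\,r(\tau)+\cR_D(Z)
\]
for some linked triple $\tau$ and some $c\ne0$. In the second case $x\in E_\tau$, so $E_\tau$ contains a vector $x'\in W'$. Since $W+\ang{x'}\subseteq W'$, we get $r(\tau)\in\cR(W')|_Z+\cR_D(Z)$. The same then holds for $r(\tau_0)|_Z$.
\end{proof}

\begin{lemma}[\textbf{Halving atoms}]\label{lem:halfatom}
For all subspaces $W\subseteq Z$ and all $D>0$ there is a family $\cE$ of at most $m^3$ subsets of $Z$ with the following property. Suppose that $x\in Z$, $W\subseteq W'\subseteq Z$, and $W'$ imitates $x$ on $\cE$. Then every $\rho\in\cK_{2D}(W)$ with $\rho|_{W+\ang x}=0$ satisfies $\rho|_{W'}\in\cK_D(W')$.
\end{lemma}

\begin{proof}
Call a class \emph{elementary} if it has the form $[a]$ or $[a]-[a']$, for $W$-atoms $a$ and $a'$. There are at most $m+m^2\le m^3$ such classes. For each elementary class $\delta$, put into $\cE$ the set
\[
E_\delta=\big\{x'\in Z:\ \delta|_{W+\ang{x'}}\in\cK_D(W+\ang{x'})\big\}.
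\]
Consider the map
\[
\cK_{2D}(W)\longrightarrow\cK(W+\ang x)\big/\cK_D(W+\ang x)
\]
given by restriction. The target has a basis consisting of the atoms of dimension greater than $D$. A decomposition of a system of dimension at most $2D$ has at most one summand of dimension greater than $D$. So the map sends each basis vector to zero or to a basis vector. Its kernel is therefore spanned by elementary classes.

The class $\rho$ lies in this kernel, so it is a combination of elementary classes $\delta$ with $x\in E_\delta$. Each of these sets $E_\delta$ contains a vector $x'\in W'$. Restricting from $W+\ang{x'}$ to $W'$ gives $\delta|_{W'}\in\cK_D(W')$.
\end{proof}

\begin{theorem}[\textbf{Lower bound for factorizations}]\label{thm:nofact}
Let $n\ge1$, $m=(n+1)^2$ and $\ell=\lfloor\log m\rfloor+1$. Let $k$ and $b$ be given by~\eqref{eq:param}, with $L=4\ell$ and $q=m^3$. Then $\{0,\dots,2^b-1\}^k$ has no factorization of size $n$.
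\end{theorem}

\begin{proof}
Suppose that there is one. For $i\le3\ell$, let $\cE_i(W,Z)$ be the family of Lemma~\ref{lem:halfrel} with $D=m^3/2^i$. For $i=3\ell+j$ with $j\in[\ell]$, let it be the family of Lemma~\ref{lem:halfatom} with $D=m/2^j$. Let $x$ and $W_0\subseteq\dots\subseteq W_L$ be given by Theorem~\ref{thm:chain}, and put $Z_i=W_i+\ang x$. Let $\rho\in\cK(0)$ be the class that Proposition~\ref{prop:casimir} attaches to $x$.

We first claim that
\[
\rho|_{Z_i}\in\cR(W_i)|_{Z_i}+\cR_{m^3/2^i}(Z_i)\qquad\text{for }0\le i\le3\ell.
\]
For $i=0$ this is Proposition~\ref{prop:casimir}, since every triple has size at most $m^3$. The step from $i-1$ to $i$ follows from the inclusion $\cR(W_{i-1})|_{W_i}\subseteq\cR(W_i)$ and from Lemma~\ref{lem:halfrel}, applied to $(W,W',Z)=(W_{i-1},W_i,Z_i)$.

For $i=3\ell$ the second summand is zero, because $m^3/2^{3\ell}<1$. So there is a class $\rho_0\in\cR(W_{3\ell})$ such that
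\[
\rho'=\rho|_{W_{3\ell}}-\rho_0\qquad\text{satisfies}\qquad\rho'|_{Z_i}=0\ \text{ for all }i\ge3\ell.
\]
We have $\rho'\in\cK_m(W_{3\ell})$. By Lemma~\ref{lem:halfatom} and induction,
\[
\rho'|_{W_{3\ell+j}}\in\cK_{m/2^j}(W_{3\ell+j})\qquad\text{for }0\le j\le\ell.
\]
Since $m/2^\ell<1$, this gives $\rho'|_{W_L}=0$. Hence $\rho|_{W_L}=\rho_0|_{W_L}\in\cR(W_L)$.

As $x\notin W_L$, there is a vector $y\perp W_L$ with $x\cdot y\ne0$. Lemma~\ref{lem:rel} gives $\deg_y\rho=0$, and Proposition~\ref{prop:casimir} gives $\deg_y\rho\ne0$. This is a contradiction.
\end{proof}

\begin{theorem}[\textbf{Lower bound for formulations}]\label{thm:main}
There is a constant $c>0$ such that the following holds for all large $N$. If $\COR(N)\subseteq P\subseteq\PSD(N)$, then every lift, every BL formulation and every moment polytope formulation of $P$ has size at least $2^{c(N/\log N)^{1/3}}$.
\end{theorem}

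\begin{proof}
Suppose that $P$ has a lift of size $n$. After adding trivial representations we may assume that $n\ge4$. Take the parameters of Theorem~\ref{thm:nofact} for size $n^2$. Then $L$ and $s$ are $O(\log n)$, so $k=O(\log^2n)$ and $b=O(\log n\log\log n)$. Lemma~\ref{lem:fact} and Theorem~\ref{thm:nofact} together force
\[
N<kb=O(\log^3n\cdot\log\log n).
\]
Therefore $\log n=\Omega((N/\log N)^{1/3})$. By Propositions~\ref{prop:bl} and~\ref{prop:moment}, a formulation of size $n$ gives a lift of size at most $n+n^5$. This only changes the constant.
\end{proof}

\section{Consequences for combinatorial polytopes}\label{sec:special}

We now derive Theorem~\ref{thm:intro2}. The statements are given for lifts, and they pass to BL and moment polytope formulations as in the last proof. The cut polytope is $\CUT(N)=\conv\{uu^T:u\in\{\pm1\}^N\}$. Its Goemans-Williamson relaxation is the set of matrices in $\PSD(N)$ with unit diagonal.

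\begin{corollary}\label{cor:cut}
If $\CUT(N)\subseteq P\subseteq\PSD(N)$, then every lift of $P$ has size $2^{\Omega((N/\log N)^{1/3})}$.
\end{corollary}

\begin{proof}
Define $J:\R^N\to\R^{N-1}$ by $(Ju)_i=(u_N-u_i)/2$. Every vector in $\{0,1\}^{N-1}$ is the image of a sign vector. So the linear image $JPJ^T$ lies between $\COR(N-1)$ and $\PSD(N-1)$, and Theorem~\ref{thm:main} applies to it.
\end{proof}

\begin{corollary}\label{cor:tsp}
Every lift of the traveling salesman polytope on $N$ cities has size $2^{\Omega(N^{1/6}/\log^{1/3}N)}$. The same holds for the stable set polytope of some graph on $N$ vertices.
\end{corollary}

\begin{proof}
Fiorini et al.~\cite{FMPTW} show that $\COR(r)$ is a linear image of a face of the traveling salesman polytope on $O(r^2)$ cities. They show the same for the stable set polytope of a graph with $O(r^2)$ vertices. Both statements persist when the number of cities or vertices is increased: in the first case fix an edge and contract it, and in the second add an isolated vertex. A face is an affine section, so we may apply Theorem~\ref{thm:main} with $r=\Omega(\sqrt N)$.
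\end{proof}

\section{Conclusion and open questions}\label{sec:open}

We have shown that passing from commutative to non-commutative groups does not give small formulations of the cut, traveling salesman or stable set polytopes, and does not subsume semidefinite programming. Several questions remain.

\begin{enumerate}
\item Does the perfect matching polytope have a BL or moment polytope formulation of polynomial size? This is the example singled out in~\cite{GGOW,BFGOWW}, and we do not settle it. Our proof uses only the positions of the zeros in the slack matrix. For matchings, the nonzero entries can be covered by $O(N^4)$ rectangles~\cite{Yan}. A lower bound would therefore have to use their values, as~\cite{Rot} does.
\item Can the exponent $1/3$ be raised to $1$? Listing the vertices gives a lift of $\COR(N)$ of size $2^N$. We lose one factor of $\log n$ to the length of the chain, and another to the bit length of $x$.
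\item Is there a version for approximations? Our argument needs inequalities that are exactly tight. It does not rule out small moment polytopes that match the Goemans-Williamson approximation ratio for Max-Cut.
\end{enumerate}

\begin{thebibliography}{FMP{\etalchar{+}}15}
\small

\bibitem[BCCT08]{BCCT} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao. The Brascamp-Lieb inequalities: finiteness, structure and extremals. \emph{Geom. Funct. Anal.} 17, 2008.

\bibitem[BH06]{BH} F.~Berchtold and J.~Hausen. GIT equivalence beyond the ample cone. \emph{Michigan Math. J.} 54, 2006.

\bibitem[Bri87]{Brion} M.~Brion. Sur l'image de l'application moment. \emph{Lecture Notes in Math.} 1296, 1987.

\bibitem[BFG+19]{BFGOWW} P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter and A.~Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. \emph{FOCS}, 2019. arXiv:1910.12375.

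\bibitem[DW00]{DW} H.~Derksen and J.~Weyman. Semi-invariants of quivers and saturation for Littlewood-Richardson coefficients. \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem[DSW26]{DSW} M.~L.~Do\u{g}an, K.~Sakabe and M.~Walter. Convex optimization on moment polytopes: Hadamard mirror descent and efficient algorithms for quantum functionals and other tensor parameters. arXiv:2609.06633, 2026.

\bibitem[FMP+15]{FMPTW} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary and R.~de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{J. ACM} 62, 2015.

\bibitem[FR21]{FR} C.~Franks and P.~Reichenbach. Barriers for recent methods in geodesic optimization. \emph{CCC}, 2021.

\bibitem[FSG23]{FSG} C.~Franks, T.~Soma and M.~X.~Goemans. Shrunk subspaces via operator Sinkhorn iteration. \emph{SODA}, 2023.

\bibitem[GGOW18]{GGOW} A.~Garg, L.~Gurvits, R.~Oliveira and A.~Wigderson. Algorithmic and optimization aspects of Brascamp-Lieb inequalities, via operator scaling. \emph{Geom. Funct. Anal.} 28, 2018. arXiv:1607.06711.

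\bibitem[GW95]{GW} M.~X.~Goemans and D.~P.~Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM} 42, 1995.

\bibitem[GPT13]{GPT} J.~Gouveia, P.~A.~Parrilo and R.~R.~Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38, 2013.

\bibitem[Gro97]{Gro} F.~D.~Grosshans. \emph{Algebraic Homogeneous Spaces and Invariant Theory}. Lecture Notes in Math. 1673, 1997.

\bibitem[HIOS23]{HIOS} H.~Hirai, Y.~Iwamasa, T.~Oki and T.~Soma. Algebraic combinatorial optimization on the degree of determinants of noncommutative symbolic matrices. arXiv:2310.15502, 2023.

\bibitem[KW15]{KW} V.~Kaibel and S.~Weltge. A short proof that the extension complexity of the correlation polytope grows exponentially. \emph{Discrete Comput. Geom.} 53, 2015. arXiv:1307.3543.

\bibitem[Kin94]{King} A.~D.~King. Moduli of representations of finite dimensional algebras. \emph{Quart. J. Math.} 45, 1994.

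\bibitem[KL26]{KL} P.~K.~Kothari and A.~D.~Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem[Kra15]{Kra} H.~Krause. Krull-Schmidt categories and projective covers. \emph{Expo. Math.} 33, 2015.

\bibitem[LRS15]{LRS} J.~R.~Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.

\bibitem[MW19]{MW} V.~Makam and A.~Wigderson. Singular tuples of matrices is not a null cone (and, the symmetries of algebraic varieties). arXiv:1909.00857, 2019.

\bibitem[Nes84]{Ness} L.~Ness. A stratification of the null cone via the moment map. With an appendix by D.~Mumford. \emph{Amer. J. Math.} 106, 1984.

\bibitem[Ope26]{OAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Raz92]{Raz} A.~A.~Razborov. On the distributional complexity of disjointness. \emph{Theoret. Comput. Sci.} 106, 1992.

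\bibitem[Rot17]{Rot} T.~Rothvoss. The matching polytope has exponential extension complexity. \emph{J. ACM} 64, 2017.

\bibitem[Tot94]{Tot} B.~Totaro. Tensor products of semistables are semistable. In \emph{Geometry and Analysis on Complex Manifolds}, World Scientific, 1994.

\bibitem[Yan91]{Yan} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43, 1991.

\end{thebibliography}

\end{document}
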